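\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ee}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\BR}{BR}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Fictitious play in random order]
{Fictitious play in random order has no regret in every finite game}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Fictitious play is the oldest learning procedure of game theory. In discrete time it has two known defects: the regret of the players need not vanish and, contrary to a conjecture of Karlin, no polynomial rate of convergence is valid for all zero-sum games. We prove that both defects disappear for almost every order of play. Along such an order, and simultaneously in all finite games, exact best responses have average regret $O(\sqrt{\log t/t})$. Hence play approaches the set of coarse correlated equilibria, and in every zero-sum game it converges with Karlin's exponent $1/2$, which is optimal. The same rate holds in zero-sum games with simultaneous moves if observations are missed with an arbitrarily small probability. We also obtain sharp-order bounds for the stationary measures of the asynchronous best-response dynamics with constant step size.
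\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \textit{fictitious play} a finite game is played repeatedly, and every player keeps a record of the actions of the others. A player who \textit{revises} does two things:
\begin{itemize}
\item she adds the current actions of her opponents to her record; and
\item she adopts a best response to the whole record.
\end{itemize}
To complete the description one has to say who revises when. In the original procedure of G.~Brown~\cite{Brown} two players take turns (see~\cite{Berger}), while in the version found in most textbooks all players revise at every date. If old observations are discounted geometrically, one obtains the \textit{discretized best-response dynamics}, which for a single population reads
\begin{equation}\label{eq:disc}
x_{t+1}=(1-\varepsilon)x_t+\varepsilon\BR(x_t).
\end{equation}

In continuous time, fictitious play leaves the players with no regret, so play approaches the set of coarse correlated equilibria~\cite{FL,MSS,OvS}. In discrete time this fails already in $2\times2$ games. D.~Fudenberg and D.~Levine~\cite{FL} and D.~Monderer, D.~Samet and A.~Sela~\cite{MSS} recovered the conclusion under the hypothesis that actions change infrequently along the orbit. The usual way to get an unconditional result, since J.~Hannan~\cite{Hannan}, is to give up exact best responses and to perturb or regularize them.

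The second defect concerns speed. J.~Robinson~\cite{Rob} proved convergence in zero-sum games, and her argument gives the rate $O(t^{-1/(m+n-2)})$ for an $m\times n$ game~\cite{Shapiro}. S.~Karlin~\cite{Karlin} conjectured the rate $O(t^{-1/2})$. This holds, under conditions on ties, for diagonal games~\cite{ALW21} and for generalized Rock-Paper-Scissors games~\cite{LPSW}. It was disproved by C.~Daskalakis and Q.~Pan~\cite{DP} using adversarial tie-breaking, and by Y.~Wang~\cite{Wang} without ties. Recently J.~Abernethy, J.~Lazarsfeld and A.~Wibisono~\cite{ALW26} found, for every $k\geq2$, a game in which simultaneous fictitious play meets no ties after the first round and converges at the rate $\Theta(t^{-1/k})$.

The starting point of this work is the paper of J.~P.~Gaiv\~ao and T.~Peixe~\cite{GP}, who, following P.~Bednarik and J.~Hofbauer~\cite{BH}, determined the attractor of~\eqref{eq:disc} for the Rock-Paper-Scissors game. In the zero-sum case their formulas place the outermost periodic orbit at a distance of order $\sqrt\varepsilon$ from the equilibrium, which is Karlin's scale. They end by proposing the study of random versions of~\eqref{eq:disc} and of their stationary measures.

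We keep the best responses exact and let only the timing be random. Suppose that there are $N\geq2$ players and that at date $t$ the single player $\omega_t$ revises. We call $\omega\in\{1,\ldots,N\}^{\Nn}$ the \textit{schedule}, and give the set of schedules the uniform Bernoulli measure. Ties are broken by a fixed priority. Denote by $r_k(t)$ the average regret of player $k$ over \textit{all} dates up to $t$; precise definitions are in Section~\ref{sec:prelim}. Our main result is the following.

\begin{thm}\label{th:main}
For almost every schedule, the following holds simultaneously for all finite $N$-player games, all priorities and all initial conditions:
\begin{enumerate}
\item each player changes action $O(\sqrt{t\log t})$ times up to date $t$;
\item $|r_k(t)|=O(\sqrt{\log t/t})$ for each player $k$, so the empirical distribution of play converges to the set of coarse correlated equilibria;
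\item in a two-player zero-sum game, the empirical frequencies and the beliefs both have duality gap $O(\sqrt{\log t/t})$.
\end{enumerate}
For every normal schedule, the same holds with $o(t)$ in \textup{(1)} and $o(1)$ in \textup{(2)} and \textup{(3)}.
\end{thm}

A schedule is \textit{normal} if each word of length $\ell$ occurs in it with frequency $N^{-\ell}$. Champernowne's sequence is an example, so the last statement covers explicit deterministic processes. For two players, the process is simply Brown's procedure with a coin deciding whose turn it is: the mover best responds to all past moves of her opponent. In Section~\ref{sec:examples} we show that (1) and (2) fail for strict alternation, and that the exponent $1/2$ in (3) is optimal.

For a given game we have explicit bounds, which also cover simultaneous moves. Let $d$ be the sum of the numbers of actions of the players.

\begin{thm}\label{th:quant}
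Suppose that the sets $\omega_t\subset\{1,\ldots,N\}$ of revising players are independent and identically distributed, and that each singleton has probability at least $\pi>0$. Assume that
\begin{itemize}
\item[(a)] at most one player revises at each date; or
\item[(b)] the game is two-player zero-sum.
\end{itemize}
Then for every $k$, $t\geq1$ and $\delta\in(0,1)$, with probability at least $1-\delta$,
$$
r_k(t)\leq\frac{c_k}{\pi t}+6\sqrt{\frac{\log(3dV_t/\delta)}{\pi t}}.
$$
Here payoffs lie in $[0,1]$, $c_k$ is the oscillation of the initial score of player $k$, and $V_t$ is the number of possible states at date $t$. For two players $V_t\leq(t+1)^d$. For any $N$, if the payoffs are multiples of $1/M$, then $V_t\leq(Mt+1)^d$.
\end{thm}

Case (b) includes the textbook process in which each player overlooks each round independently with probability $p\in(0,1)$. With zero initial scores, its duality gap is, with high probability,
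$$
O\left(\sqrt{\frac{d\log t}{p(1-p)\,t}}\right)
$$
in every zero-sum game, with an absolute constant. Thus the slow rates of~\cite{Wang,ALW26} do not survive any such $p$. In case (a), with a uniform schedule, zero initial scores and payoffs that are multiples of $1/M$, play reaches an $\eta$-approximate coarse correlated equilibrium in $O(Nd\,\eta^{-2}\log(NdM/\eta))$ steps.

We also treat constant step sizes. If the players revise in random order, then in every finite game the long-run regret is $O(\sqrt{Nd\varepsilon})$, and so is the long-run duality gap in zero-sum games (Theorem~\ref{th:const}). So the scale $\sqrt\varepsilon$ seen in Rock-Paper-Scissors is an upper bound for all games. For the model proposed in~\cite{GP}, a single population with random step sizes, we prove the bound $O(\varepsilon^{1/4})$ in every symmetric zero-sum game (Theorem~\ref{th:one}). We do not claim that this last exponent is optimal. The general results known to us for constant steps~\cite{HS,RS} describe the limit $\varepsilon\to0$ without a rate.

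The closest earlier work is on best responses to a random sample of the past~\cite{EKW,LT}. Z.~Li and A.~Tewari~\cite{LT} prove that there is no regret if the entire past is sampled afresh at each date. When each observation is kept or discarded once and for all, as it is here, they obtain a bound against oblivious opponents only, and show that an adaptive opponent can force linear regret. Other fictitious players are adaptive, and Theorem~\ref{th:main} says that they nevertheless cannot do this. Asynchronous fictitious play in potential games is studied in~\cite{SKXL}. Regularized optimistic algorithms attain faster rates than ours~\cite{DFG}; our subject is the unperturbed best response.

The proof rests on the observation that a revision is an injective map. By the classical be-the-leader inequality~\cite{Hannan,KV}, a player has no regret on the dates at which she has just revised. By injectivity the process can be run backwards, and in reversed time those dates are a random sample of all dates. The combination of forward and backward martingales is borrowed from the theory of reversible Markov processes~\cite{LZ,Peyre}. For constant steps we use instead an inequality between entropy and dimension in the style of F.~Ledrappier~\cite{Led}, together with the idea that slow growth of entropy forces almost invariance~\cite{BDKY}.

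Section~\ref{sec:prelim} defines the process and proves its basic properties. Section~\ref{sec:reversal} contains the time reversal argument, and Section~\ref{sec:disc} makes it uniform over all games. Theorems~\ref{th:main} and~\ref{th:quant} are proved in Section~\ref{sec:proof}. Section~\ref{sec:stat} deals with constant steps, using two lemmas from Appendix~\ref{sec:app}. Section~\ref{sec:examples} gives two examples and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fictitious play with a schedule}
Player $k\in\{1,\ldots,N\}$ has a finite set of actions $S_k$ and a payoff function $u_k\colon S\to[0,1]$, where $S=\prod_kS_k$. Let $d=\sum_k|S_k|$. For a profile $a\in S$ we write $a^{-k}$ for the actions of the opponents of $k$, and
$$
U_k(a)=\left(u_k(i,a^{-k})\right)_{i\in S_k},\qquad G_{k,i}(a)=u_k(i,a^{-k})-u_k(a).
$$
The vector $U_k(a)$ depends only on $a^{-k}$.

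A \textit{state} is a vector $z=(z^1,\ldots,z^N)\in\Rr^d$, where $z^k\in\Rr^{S_k}$ is the \textit{score} of player $k$. The largest coordinate of a vector $v$ is denoted by $\psi(v)$. A \textit{priority} is a linear order on each $S_k$. The \textit{leader} of $z^k$ is the first action $i$ with $z^k(i)=\psi(z^k)$, and $\beta(z)\in S$ is the profile of leaders. For a set $K$ of players define $T_K\colon\Rr^d\to\Rr^d$ by
$$
(T_Kz)^k=\begin{cases}z^k+U_k(\beta(z)),&k\in K,\\ z^k,&k\notin K.\end{cases}
$$
We identify $k$ with $\{k\}$. Given an initial state $z_0$ and sets $\omega_1,\omega_2,\ldots$, \textit{fictitious play} is the sequence
$$
z_s=T_{\omega_s}z_{s-1},\qquad a_s=\beta(z_s).
$$
Let $c_k=\max_{i,j}\left(z_0^k(i)-z_0^k(j)\right)$. The \textit{average regret} of player $k$ is
$$
r_k(t)=\max_{i\in S_k}\frac1t\sum_{s=1}^tG_{k,i}(a_s).
$$
A probability measure on $S$ is a \textit{coarse correlated equilibrium} if every $G_{k,i}$ has non-positive mean, and an $\eta$-approximate one if these means are at most $\eta$. The \textit{belief} of $k$ at date $t$ is the empirical distribution of $a_{s-1}^{-k}$ over the dates $s\leq t$ with $k\in\omega_s$.

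A two-player game is \textit{zero-sum} if $u_1+u_2=1$. If $A$ is the matrix of $u_1$, the \textit{duality gap} of a pair of mixed strategies is
$$
\gap(x,y)=\max_i(Ay)_i-\min_j(A^\top x)_j.
$$
It is non-negative and vanishes exactly at the Nash equilibria. For the empirical frequencies $\bar x_t,\bar y_t$ of the actions in $a_1,\ldots,a_t$ we have
\begin{equation}\label{eq:gap}
\gap(\bar x_t,\bar y_t)=r_1(t)+r_2(t).
\end{equation}

\subsection{Properties of a revision}
Let $e_i$ be the canonical basis vectors.

\begin{lem}\label{lem:mono}
If $v,v'\in\Rr^{S_k}$ have leaders $i,i'$, then $(v-v')\cdot(e_i-e_{i'})\geq0$, with equality only if $i=i'$.
\end{lem}

\begin{proof}
The product is the sum of the non-negative numbers $v(i)-v(i')$ and $v'(i')-v'(i)$. If both vanish, then $i$ and $i'$ maximize both vectors, so neither can precede the other.
\end{proof}

\begin{lem}\label{lem:inj}
In every game each $T_k$ is a bijection. In a two-player zero-sum game $T_{\{1,2\}}$ is injective.
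\end{lem}

\begin{proof}
The map $T_k$ does not change the scores of the opponents of $k$, hence it does not change $U_k(\beta(z))$. Its inverse subtracts this vector from $z^k$.

Suppose that $z$ and $\tilde z$ have the same image under $T_{\{1,2\}}$, and let $\beta(z)=(i,j)$ and $\beta(\tilde z)=(i',j')$. Then
$$
z^1-\tilde z^1=-A(e_j-e_{j'}),\qquad z^2-\tilde z^2=A^\top(e_i-e_{i'}).
$$
Therefore $(z^1-\tilde z^1)\cdot(e_i-e_{i'})+(z^2-\tilde z^2)\cdot(e_j-e_{j'})=0$. Lemma~\ref{lem:mono} gives $i=i'$ and $j=j'$, and so $z=\tilde z$.
\end{proof}

The first part of the next lemma is the be-the-leader inequality.

\begin{lem}\label{lem:btl}
For every sequence $(\omega_s)$, every $t$, $k$ and $i\in S_k$,
$$
\sum_{s\leq t,\ k\in\omega_s}G_{k,i}\left(\beta(T_kz_{s-1})\right)\leq c_k.
$$
Moreover, if $i=a_t^k$, then $\sum_{s\leq t,\ k\in\omega_s}G_{k,i}(a_{s-1})\geq0$.
\end{lem}

\begin{proof}
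Let $\ell_s=\psi(z_s^k)-z_s^k(i)\geq0$. It changes only when $k\in\omega_s$. At such a date put $b=\beta(T_kz_{s-1})=(a_s^k,a_{s-1}^{-k})$. Evaluating $z_s^k$ at the old and at the new leader gives
$$
\psi(z_{s-1}^k)+u_k(a_{s-1})\leq\psi(z_s^k)\leq\psi(z_{s-1}^k)+u_k(b).
$$
Hence $G_{k,i}(b)\leq\ell_{s-1}-\ell_s\leq G_{k,i}(a_{s-1})$. Now sum over these dates, using $0\leq\ell_0\leq c_k$, $\ell_t\geq0$, and $\ell_t=0$ when $i=a_t^k$.
\end{proof}

\section{Reversal of time}\label{sec:reversal}

When maps are composed at random, the states to which a given map is applied are a fair sample of the orbit. The states that it produces need not be. The next proposition shows that they are, provided that the maps are injective and few states can be reached.

\begin{prop}\label{prop:rev}
Let $(T_\alpha)$ be a finite family of injective maps from a set $X$ to itself, and let $\omega_1,\ldots,\omega_t$ be independent and identically distributed indices. Fix $z_0\in X$, let $z_s=T_{\omega_s}z_{s-1}$, and let $V_t$ be the number of possible values of $z_t$. Given a set $E$ of indices of probability $p$, put $\xi_s=\one\{\omega_s\in E\}-p$. Then for every $f\colon X\to[-1,1]$ and $0<L\leq pt$,
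\begin{align}
\Pp\Big(\sum_{s=1}^t\xi_sf(z_{s-1})\geq2\sqrt{ptL}\Big)&\leq e^{-L},\label{eq:fwd}\\
\Pp\Big(\sum_{s=1}^t\xi_sf(z_s)\geq2\sqrt{ptL}\Big)&\leq V_t\,e^{-L}.\label{eq:bwd}
\end{align}
\end{prop}

\begin{proof}
Let $\theta=\sqrt{L/(pt)}\leq1$. Since $e^x\leq1+x+x^2$ for $|x|\leq1$, we have
\begin{equation}\label{eq:mgf}
\Ee\,e^{\theta c\,\xi_s}\leq e^{\theta^2p}\quad\text{for every constant }c\in[-1,1].
\end{equation}
The state $z_{s-1}$ depends only on $\omega_1,\ldots,\omega_{s-1}$. Integrating successively over $\omega_t,\ldots,\omega_1$ we get
$$
\Ee\exp\Big(\theta\sum_s\xi_sf(z_{s-1})\Big)\leq e^{\theta^2pt}=e^L.
$$
As $2\theta\sqrt{ptL}=2L$, Markov's inequality gives~\eqref{eq:fwd}.

Choose a left inverse $T_\alpha^{-1}\colon X\to X$ of each map. For a fixed $y\in X$ define
$$
y_t=y,\qquad y_{s-1}=T_{\omega_s}^{-1}y_s.
$$
No conditioning is involved here, and $y_s$ depends only on $\omega_{s+1},\ldots,\omega_t$. Using~\eqref{eq:mgf} and integrating in the opposite order, we find that the event $\sum_s\xi_sf(y_s)\geq2\sqrt{ptL}$ has probability at most $e^{-L}$. If $z_t=y$, then $y_s=z_s$ for all $s$. So the event in~\eqref{eq:bwd} is contained in the union of these events over the $V_t$ possible values $y$ of $z_t$.
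\end{proof}

\section{Discrepancy of a schedule}\label{sec:disc}

In Theorem~\ref{th:main} the game may be chosen after the schedule. To allow for this, we count games and end points together. Fix the sets $S_1,\ldots,S_N$. The \textit{discrepancy} of a word $w\in\{1,\ldots,N\}^t$ is
$$
D(w)=\max\Big|\sum_{s=1}^t\Big(\one\{w_s=k\}-\frac1N\Big)\one\{a_{s-\tau}=a\}\Big|,
$$
where $a_0,\ldots,a_t$ is the play generated by $w$. The maximum is over all payoffs, priorities and initial states, and over all $k$, $a\in S$ and $\tau\in\{0,1\}$. Since the initial state is free,
\begin{equation}\label{eq:subadd}
D(ww')\leq D(w)+D(w'),\qquad D(w)\leq|w|.
\end{equation}

\begin{lem}\label{lem:disc}
There is $C=C(S_1,\ldots,S_N)$ such that a uniformly random word $w$ of length $t\geq2$ satisfies $\Pp\left(D(w)>C\sqrt{t\log t}\right)\leq t^{-2}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:inj}, an orbit can be specified by either of its end points. For $\tau=1$ we use the parameter $(u,y)$ with $y=z_0$ and run the orbit forwards. For $\tau=0$ we take $y=z_t$ and run it backwards. In both cases each difference $z_s^k(i)-z_s^k(j)$ is the value of one of the linear forms
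$$
(u,y)\longmapsto y^k(i)-y^k(j)+\sum_bn_b\left(u_k(i,b)-u_k(j,b)\right).
$$
Here $b$ runs over the profiles of the opponents of $k$, and the integer $n_b\in[-t,t]$ counts, with a sign, the observations of $b$ added or removed so far.

Suppose that two parameters give each of these forms the same sign in $\{-,0,+\}$. Then, for a given priority and direction of time, they generate the same play along every word of length $t$. Indeed, equal counts give equal profiles, and equal profiles give equal counts at the next step.

There are $m\leq d^2(2t+1)^{|S|}$ forms in $P=d+N|S|$ variables. By the standard bound on the number of faces of a hyperplane arrangement, they have at most $\sum_{l\leq P}2^l\binom ml\leq(2m+1)^P$ sign vectors. Choose one parameter for each sign vector that occurs. Then $D(w)$ is the maximum of the absolute values of at most $t^{C_1}$ sums, whose parameters do not depend on $w$, where $C_1=C_1(S_1,\ldots,S_N)$.

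Each sum is a martingale with increments bounded by $1$, in forward time if $\tau=1$ and in reversed time if $\tau=0$. By Azuma's inequality,
$$
\Pp\left(D(w)>C\sqrt{t\log t}\right)\leq2\,t^{C_1-C^2/2},
$$
and it remains to take $C$ large.
\end{proof}

\begin{prop}\label{prop:disc}
Let $D_t=D(\omega_1\cdots\omega_t)$. For almost every schedule, $D_t=O(\sqrt{t\log t})$ for every choice of $S_1,\ldots,S_N$. For every normal schedule, $D_t=o(t)$ for every such choice.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{lem:disc} and the Borel--Cantelli lemma, as there are countably many choices of the numbers of actions.

For the second, fix $\ell\geq2$ and cut $\omega_1\cdots\omega_t$ into blocks of length $\ell$ and two shorter ends. Apply~\eqref{eq:subadd} and average over the $\ell$ positions of the first cut:
$$
D_t\leq2\ell+\frac1\ell\sum_{s=0}^{t-\ell}D(\omega_{s+1}\cdots\omega_{s+\ell}).
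$$
By Lemma~\ref{lem:disc}, the mean of $D$ over the words of length $\ell$ is at most $C\sqrt{\ell\log\ell}+1$. Normality gives $\limsup_tD_t/t\leq(C\sqrt{\ell\log\ell}+1)/\ell$, and $\ell$ is arbitrary.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and~\ref{th:quant}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix a schedule, a game, a priority and an initial state, and let $E_t=|S|D_t+1$. By the definition of discrepancy, for every $g\colon S\to[-1,1]$, every $k$ and $\tau\in\{0,1\}$,
\begin{equation}\label{eq:sample}
\Big|\sum_{s\leq t,\ \omega_s=k}g(a_{s-\tau})-\frac1N\sum_{s=1}^tg(a_s)\Big|\leq E_t.
\end{equation}
The term $1$ in $E_t$ accounts for the shift of the second sum when $\tau=1$. By Proposition~\ref{prop:disc}, it is enough to bound each quantity in terms of $E_t$.

(1) Let $\rho(a)$ be the number of $i\in S_k$ with $u_k(i,a^{-k})<u_k(a)$. Player $k$ changes action only when $\omega_s=k$, and then her opponents keep theirs. By Lemma~\ref{lem:mono} applied to $z_s^k$ and $z_{s-1}^k$, a change strictly raises her payoff, so it raises $\rho$ by at least $1$. Hence the number of changes is at most
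$$
\sum_{s\leq t,\ \omega_s=k}\left(\rho(a_s)-\rho(a_{s-1})\right)\leq2|S_k|E_t,
$$
where we used~\eqref{eq:sample} twice with $g=\rho/|S_k|$.

(2) When $\omega_s=k$ we have $\beta(T_kz_{s-1})=a_s$. The two inequalities of Lemma~\ref{lem:btl}, together with~\eqref{eq:sample} for $g=G_{k,i}$, give
$$
-NE_t\leq t\,r_k(t)\leq N(c_k+E_t).
$$

(3) For the empirical frequencies this follows from (2) and~\eqref{eq:gap}. Applying~\eqref{eq:sample} to indicator functions and to $g=1$, we see that the beliefs differ from the frequencies by $O(E_t/t)$. Since the duality gap is Lipschitz, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:quant}]
By Lemma~\ref{lem:inj}, all the maps that occur are injective. Let $L=\log(3dV_t/\delta)$ and $\eta=2\sqrt{L/(\pi t)}$. We may assume that $L\leq\pi t$, because $r_k(t)\leq1$.

Fix $i\in S_k$, and put $f=G_{k,i}\circ\beta$ and $g=f\circ T_k$. Let $p=\Pp(k\in\omega_s)$ and $q=\Pp(\omega_s=\{k\})$, so that $p\geq q\geq\pi$. We apply Proposition~\ref{prop:rev} three times:~\eqref{eq:bwd} to $-f$ and the event $\omega_s=\{k\}$; \eqref{eq:fwd} to $g$ and the same event; and~\eqref{eq:fwd} to $-g$ and the event $k\in\omega_s$. Outside a set of probability $(V_t+2)e^{-L}\leq\delta/d$ we obtain, with all sums over $s\leq t$,
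\begin{align*}
\frac1t\sum_sf(z_s)&\leq\frac1{qt}\sum_{\omega_s=\{k\}}f(z_s)+\eta
=\frac1{qt}\sum_{\omega_s=\{k\}}g(z_{s-1})+\eta\\
&\leq\frac1t\sum_sg(z_{s-1})+2\eta
\leq\frac1{pt}\sum_{\omega_s\ni k}g(z_{s-1})+3\eta.
\end{align*}
The last sum is at most $c_k$ by Lemma~\ref{lem:btl}. A union bound over $i$ proves the inequality.

For two players, $z_t$ is determined by the number of times each of the $d$ actions has been recorded by the opponent, so $V_t\leq(t+1)^d$. If the payoffs are multiples of $1/M$, then each coordinate of $z_t-z_0$ is a multiple of $1/M$ in $[0,t]$, so $V_t\leq(Mt+1)^d$.
\end{proof}

\section{Constant step size and stationary measures}\label{sec:stat}

With a constant step there may be exponentially many reachable states, so we replace counting by dimension. Let $\mathcal A$ be a finite alphabet with probabilities $\pi_\alpha>0$. Given rates $\lambda_{\alpha,k}\in(0,1]$ with minimum $\lambda_*<1$, and arbitrary vectors $U_k(a)\in[-1,1]^{S_k}$, define maps of $X=[-1,1]^d$ by
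\begin{equation}\label{eq:F}
(F_\alpha z)^k=\lambda_{\alpha,k}z^k+(1-\lambda_{\alpha,k})U_k(\beta(z)).
\end{equation}
Here $N=1$ is allowed. We consider $z_s=F_{\omega_s}z_{s-1}$ and $a_s=\beta(z_s)$, where the letters $\omega_s$ are independent with law $(\pi_\alpha)$. A probability measure $\mu$ on $X$ is \textit{stationary} if $\mu=\sum_\alpha\pi_\alpha F_\alpha\mu$, where $F_\alpha\mu$ is the image measure. Both $\beta$ and $F_\alpha$ depend on the priority. We write $\|\mu-\nu\|=\sup_B|\mu(B)-\nu(B)|$.

\begin{prop}\label{prop:stat}
For the maps~\eqref{eq:F} the following holds.
\begin{enumerate}
\item For every initial state and priority, almost surely every limit point of $\frac1t\sum_{s\leq t}\delta_{(z_s,a_s)}$ is a convex combination of laws of $(z,\beta(z))$, each taken for some priority under a measure that is stationary for that priority. In particular, some priority has a stationary measure, and hence an ergodic one.
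\item If the maps $F_\alpha$ are injective and $\mu$ is stationary, then
$$
\sum_\alpha\pi_\alpha\|F_\alpha\mu-\mu\|^2\leq\frac d2\log\frac1{\lambda_*}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
Item (1) is Lemma~\ref{lem:limit}, followed by the ergodic decomposition. Item (2) follows from Lemma~\ref{lem:entropy} and Pinsker's inequality $2\|\nu-\mu\|^2\leq\KL(\nu\,|\,\mu)$, where $\KL$ is the relative entropy.
\end{proof}

By item (1), to bound the long-run average of a continuous function of $(z,a)$ it suffices to bound its mean under all stationary measures, for all priorities.

\subsection{Random order}
Let $\lambda=1-\varepsilon\in(0,1)$. At each date a uniformly chosen player $k$ replaces her score by $\lambda z^k+\varepsilon U_k(\beta(z))$, with $U_k$ as in Section~\ref{sec:prelim}. For two populations in states $x$ and $y$, whose scores are their expected payoff vectors, this is the following form of~\eqref{eq:disc}: a fair coin sends $(x,y)$ to
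\begin{equation}\label{eq:two}
\left(\lambda x+\varepsilon\BR_1(y),\,y\right)\quad\text{or}\quad\left(x,\,\lambda y+\varepsilon\BR_2(x)\right).
\end{equation}
Here and below, $\BR$ is the pure best response selected by the priority.

\begin{thm}\label{th:const}
For every finite game, priority and initial state in $X$, almost surely
$$
\limsup_{t\to\infty}r_k(t)\leq\sqrt{\tfrac12Nd\log(1/\lambda)},\qquad k=1,\ldots,N.
$$
In a two-player zero-sum game, from every initial condition the process~\eqref{eq:two} almost surely satisfies
$$
\limsup_{t\to\infty}\frac1t\sum_{s=1}^t\gap(x_s,y_s)\leq\sqrt{2d\log(1/\lambda)}.
$$
\end{thm}

\begin{proof}
The maps $F_k$ are injective, as in Lemma~\ref{lem:inj}. Let $\mu$ be stationary and $\theta_k=\|F_k\mu-\mu\|$. By Proposition~\ref{prop:stat},
\begin{equation}\label{eq:theta}
\sum_k\theta_k^2\leq\tfrac12Nd\log(1/\lambda).
\end{equation}
Only $F_k$ changes $z^k$, so stationarity implies that $z^k$ has the same law under $\mu$ and $F_k\mu$. Comparing means gives $\int z^k\,d\mu=\int U_k\circ\beta\,d\mu$. Moreover,
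$$
\psi\left((F_kz)^k\right)\leq\lambda\psi(z^k)+\varepsilon\,u_k(\beta(F_kz)).
$$
Integrating this inequality we get, for each $i\in S_k$,
\begin{align*}
\int u_k\left(i,\beta(z)^{-k}\right)d\mu&\leq\int\psi(z^k)\,d\mu\\
&\leq\int u_k\circ\beta\,d(F_k\mu)\leq\int u_k\circ\beta\,d\mu+\theta_k.
\end{align*}
Thus $\int G_{k,i}\circ\beta\,d\mu\leq\theta_k$. In the zero-sum case the gap equals $\psi(z^1)+\psi(z^2)-1$, whose mean is therefore at most $\theta_1+\theta_2$. Both claims now follow from~\eqref{eq:theta} and item (1) of Proposition~\ref{prop:stat}.
\end{proof}

\subsection{One population with random steps}
We now turn to the model proposed in~\cite{GP},
\begin{equation}\label{eq:one}
x_s=(1-\varepsilon h_s)x_{s-1}+\varepsilon h_s\BR(x_{s-1}).
\end{equation}
We take the $h_s$ independent and identically distributed, with finitely many values in $(0,1]$, and a $d\times d$ payoff matrix $A$ with entries in $[-1,1]$. In the variable $z=Ax$ this is~\eqref{eq:F} with $N=1$ and $U_1(i)=Ae_i$. So for every game there is a priority with an ergodic stationary measure. The game is symmetric zero-sum when $A^\top=-A$, and then $\gap(x,x)=2\psi(Ax)$.

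\begin{thm}\label{th:one}
Suppose that $A^\top=-A$ and that $h_s$ is not constant. There is $C$, depending only on $A$ and on the law of $h_s$, such that for every $\varepsilon\in(0,\frac12]$ and every initial condition, almost surely
$$
\limsup_{t\to\infty}\frac1t\sum_{s=1}^t\gap(x_s,x_s)\leq C\varepsilon^{1/4}.
$$
\end{thm}

\begin{proof}
We may assume $A\neq0$. The letters are the values $h$ of $h_s$, and
$$
F_hz=z+\varepsilon hv,\qquad v=Ae_i-z\in[-2,2]^d,\qquad i=\beta(z).
$$
If $F_hz=F_hz'$ and $i'=\beta(z')$, then $z-z'$ is a multiple of $A(e_i-e_{i'})$, hence orthogonal to $e_i-e_{i'}$. By Lemma~\ref{lem:mono}, $i=i'$, so $F_h$ is injective. Let $\mu$ be stationary. Since $-\log(1-\varepsilon)\leq2\varepsilon$, Proposition~\ref{prop:stat} gives
\begin{equation}\label{eq:tvh}
\|F_h\mu-\mu\|\leq\sqrt{d\varepsilon/\pi_h}.
\end{equation}

If $j=\beta(F_hz)$, then $z(j)\leq z(i)$ and $(F_hz)(j)\geq(F_hz)(i)$, so $A_{ji}\geq A_{ii}=0$. Let $m(z)\geq0$ be the largest of these numbers $A_{ji}$ as $h$ varies. Then $\psi(F_hz)\leq(1-\varepsilon h)\psi(z)+\varepsilon h\,m(z)$, and stationarity yields
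\begin{equation}\label{eq:psim}
\int\psi\,d\mu\leq\int m\,d\mu.
\end{equation}

We detect $m$ by comparing two step sizes $h_-<h_+$. For $\eta>0$ let $\psi_\eta(z)=\eta\log\sum_le^{z(l)/\eta}$, so that $\psi\leq\psi_\eta\leq\psi+\eta\log d$, and define
$$
Q_\eta(z)=\frac{\psi_\eta(F_{h_+}z)-\psi_\eta(z)}{\varepsilon h_+}-\frac{\psi_\eta(F_{h_-}z)-\psi_\eta(z)}{\varepsilon h_-}.
$$
The second derivative of $\sigma\mapsto\psi_\eta(z+\sigma v)$ is $\Var_p(v)/\eta$, where $p$ is the probability vector with $p_l$ proportional to $e^{(z(l)+\sigma v(l))/\eta}$. By the mean value theorem for divided differences,
$$
Q_\eta(z)=\frac{\varepsilon(h_+-h_-)}{2\eta}\Var_p(v)\quad\text{for some }\sigma\in(0,\varepsilon).
$$
In particular $Q_\eta\leq2\varepsilon/\eta$.

Take $\eta=\varepsilon$, and suppose that $m(z)=A_{ji}>0$ with $j=\beta(F_hz)$. Each coordinate of $z+\sigma v$ is within $2\varepsilon$ of the corresponding coordinates of $z$ and of $F_hz$. So its coordinates $i$ and $j$ are within $4\varepsilon$ of its maximum, and $p_i,p_j\geq e^{-4}/d$. Also $v(j)-v(i)\geq A_{ji}$. Hence $\Var_p(v)\geq A_{ji}^2/(2e^4d)$. It follows that
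$$
Q_\varepsilon\geq\kappa\,m\ \text{ on }X,\qquad\kappa=\frac{(h_+-h_-)A_{\min}}{4e^4d},
$$
where $A_{\min}$ is the least positive entry of $A$.

Now take $\eta\geq\varepsilon$. Since $|\psi_\varepsilon-\psi_\eta|\leq\eta\log d$, the bound~\eqref{eq:tvh} gives $\int(Q_\varepsilon-Q_\eta)\,d\mu\leq C'\eta/\sqrt\varepsilon$, where $C'$ depends only on $d$ and the law of $h_s$. Therefore
$$
\kappa\int m\,d\mu\leq\frac{2\varepsilon}\eta+\frac{C'\eta}{\sqrt\varepsilon}.
$$
Choose $\eta=\varepsilon^{3/4}$, and conclude by~\eqref{eq:psim} and item (1) of Proposition~\ref{prop:stat}.
\end{proof}

\section{Two examples}\label{sec:examples}

\subsection{Strict alternation has regret}
Let both players have actions $+$ and $-$, with
$$
u_1(+,+)=u_2(+,-)=\tfrac12,\qquad u_1(-,-)=u_2(-,+)=1,
$$
and all other payoffs zero. Put $p=4(z^1(+)-z^1(-))$ and $q=4(z^2(+)-z^2(-))$. A revision of player $1$ adds $2$ to $p$ if $q>0$, and $-4$ if $q<0$. A revision of player $2$ adds $-2$ to $q$ if $p>0$, and $4$ if $p<0$. Brown's schedule $1212\cdots$ has the periodic orbit
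$$
(-1,3)\to(1,3)\to(1,1)\to(3,1)\to(3,-1)\to(-1,-1)\to(-1,3),
$$
which meets no ties. Over one period player $2$ earns $3/2$, while the constant action $+$ would earn $2$. So $r_2(t)\to1/12$, and actions change with positive frequency.

\subsection{The exponent $1/2$ is optimal}
Consider Matching Pennies, with actions $\pm1$ and $u_1=1-u_2=\one\{a^1=a^2\}$. Put $p=z^1(1)-z^1(-1)$, $q=z^2(1)-z^2(-1)$ and $W=|p|+|q|=a^1p+a^2q$. A revision of player $1$ adds $a^2$ to $p$, and a revision of player $2$ adds $-a^1$ to $q$. Hence
$$
W_s\geq W_{s-1}+\zeta_s,\qquad\zeta_s=(-1)^{\omega_s+1}a_{s-1}^1a_{s-1}^2.
$$
For a random schedule the $\zeta_s$ are independent fair signs. Starting from zero scores, the duality gap of the beliefs is at least $W_t/(2t)$. By the law of the iterated logarithm, almost surely it exceeds $\frac12\sqrt{\log\log t/t}$ infinitely often. So the exponent in item (3) of Theorem~\ref{th:main} cannot be improved, and some unbounded factor in front of $t^{-1/2}$ is necessary.

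For~\eqref{eq:two} the same computation gives $W_s\geq\lambda W_{s-1}+\varepsilon\zeta_s$ and $\gap=W/2\geq0$. By the ergodic theorem, the long-run average gap is at least $\frac12\Ee\big(\varepsilon\sum_{j\geq0}\lambda^j\zeta_{j+1}\big)^+$. By Khintchine's inequality this is at least a constant times $\sqrt\varepsilon$. So the order of the gap in Theorem~\ref{th:const} is sharp.

\section{Conclusion and open problems}\label{sec:concl}

The persistent regret of discrete fictitious play and its slow convergence in zero-sum games both require an atypical order of play. For almost every order, exact best responses have no regret in any finite game, and they solve every zero-sum game with Karlin's exponent. These are statements about players who all follow the procedure. They give no guarantee against an arbitrary opponent, and they do not assert convergence to Nash equilibrium in general games.

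Several questions remain. The optimal factor in Theorem~\ref{th:main} lies between $\sqrt{\log\log t}$ and $\sqrt{\log t}$, and we do not know whether the expected duality gap is $O(t^{-1/2})$ in every zero-sum game. In a general game a simultaneous revision need not be injective, and it would be interesting to decide whether missed observations still remove regret there. Finally, Theorem~\ref{th:one} gives an exponent independent of the game for~\eqref{eq:one}, but leaves open its best value, as well as the case of Markov step sizes suggested in~\cite{GP}.

\appendix
\section{Lemmas on stationary measures}\label{sec:app}

The maps~\eqref{eq:F} are discontinuous, so limits of empirical measures need not be stationary. Since they act on each score by a homothety, the only thing that can change in the limit is the priority. We indicate a priority $\prec$ by a superscript.

\begin{lem}\label{lem:limit}
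For every initial state and priority, almost surely every limit point of $\frac1t\sum_{s\leq t}\delta_{(z_s,a_s)}$ is a convex combination, over priorities $\prec$, of laws of $(z,\beta^\prec(z))$ under measures stationary for $(F_\alpha^\prec)$.
\end{lem}

\begin{proof}
Let $\mathcal A^*$ be the set of finite words, and let $F_w^\prec$ be the composition along $w$, with the first letter applied first. Define
$$
\iota_\prec(z)=\Big(z,\left(\beta^\prec(F_w^\prec z)\right)_{w\in\mathcal A^*}\Big)\in X\times S^{\mathcal A^*}.
$$
The target is a compact metrizable space. Let $Z_\prec=\iota_\prec(X)$, which is a Borel graph, and $Z=\bigcup_\prec Z_\prec$.

We claim that $Z$ is closed. There are finitely many priorities, so it is enough to consider a convergent sequence $\iota_\prec(y_n)$ with $y_n\to y$. Let $\Delta_n=y_n-y$. After passing to a subsequence, the signs of all differences $\Delta_n^k(i)-\Delta_n^k(j)$ do not depend on $n$. Let $\prec'$ order each $S_k$ by decreasing $\Delta_n^k$, with ties resolved by $\prec$. Suppose that, for a word $w$ and all large $n$, the $k$-th block of $F_w^\prec y_n-F_w^{\prec'}y$ is a fixed positive multiple of $\Delta_n^k$ for every $k$. This is true for the empty word. For large $n$, the maximizers of $(F_w^\prec y_n)^k$ are then those maximizers of $(F_w^{\prec'}y)^k$ at which $\Delta_n^k$ is largest. Hence
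$$
\beta^\prec(F_w^\prec y_n)=\beta^{\prec'}(F_w^{\prec'}y).
$$
The next letter thus applies the same affine map to both points, and the supposition passes to $w\alpha$. By induction $\iota_\prec(y_n)\to\iota_{\prec'}(y)\in Z$, as claimed.

For $(z,\gamma)\in X\times S^{\mathcal A^*}$ let $\hat F_\alpha(z,\gamma)=(z',\gamma')$, where $z'$ is given by~\eqref{eq:F} with $\gamma(\emptyset)$ in place of $\beta(z)$, and $\gamma'(w)=\gamma(\alpha w)$. These maps are continuous and $\hat F_\alpha\circ\iota_\prec=\iota_\prec\circ F_\alpha^\prec$. So our orbit lifts to an orbit $\hat z_s$ in $Z$. For continuous $\varphi$, the variables
$$
\varphi(\hat z_s)-\sum_\alpha\pi_\alpha\varphi(\hat F_\alpha\hat z_{s-1})
$$
are bounded martingale differences, so their averages tend to zero almost surely. Using a countable dense set of $\varphi$, we see that almost surely every limit point $\hat\mu$ of the empirical measures of $\hat z_s$ is stationary for $(\hat F_\alpha)$. Since $Z$ is closed, $\hat\mu(Z)=1$.

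We have $Z_\prec\subset\hat F_\alpha^{-1}Z_\prec$ for each $\alpha$, and stationarity forces equality up to $\hat\mu$-null sets. The same invariance then holds for Boolean combinations of the sets $Z_\prec$, and the restriction of $\hat\mu$ to any of them is stationary. So $\hat\mu$ is a convex combination of stationary measures, each carried by a single $Z_\prec$. Each of these has the form $\iota_\prec\mu$ with $\mu$ stationary for $(F_\alpha^\prec)$. To finish, apply the continuous map $(z,\gamma)\mapsto(z,\gamma(\emptyset))$.
\end{proof}

In the next proof $I$ denotes mutual information and $H$ Shannon entropy. We use the chain rule, the data processing inequality, the capacity of the Gaussian channel, and the lower semicontinuity of $I$ under weak convergence of joint laws; see~\cite{PW}.

\begin{lem}\label{lem:entropy}
If the maps $F_\alpha$ are injective and $\mu$ is stationary, then
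$$
\sum_\alpha\pi_\alpha\KL(F_\alpha\mu\,|\,\mu)\leq d\log(1/\lambda_*).
$$
\end{lem}

\begin{proof}
Take independent random variables $z$ with law $\mu$, $\alpha$ with law $(\pi_\alpha)$, and $\Gamma$ standard Gaussian in $\Rr^d$. Put $a=\beta(z)$, $y=F_\alpha z$ and $y_r=y+r\Gamma$. Then $y$ has law $\mu$, and the sum to be bounded is $I(\alpha;y)$. Let $J(r)=I(z;z+r\Gamma)$. Since $z\in[-1,1]^d$,
\begin{equation}\label{eq:cap}
0\leq J(r)\leq\frac d2\log(1+r^{-2}).
\end{equation}

Given $y$, the variable $y_r$ is independent of $\alpha$. By injectivity, $a$ is a function of $(\alpha,y)$. Hence the chain rule gives
\begin{equation}\label{eq:chain}
J(r)=I(y;y_r)=I(\alpha;y_r)+I(a;y_r\,|\,\alpha)+I(y;y_r\,|\,a,\alpha).
\end{equation}
By lower semicontinuity,
$$
\liminf_{r\to0}I(\alpha;y_r)\geq I(\alpha;y),\qquad
\liminf_{r\to0}I(a;y_r\,|\,\alpha)\geq I(a;y\,|\,\alpha)=H(a).
$$
Given $(a,\alpha)$, we have $y=\Lambda z+\text{const}$, where $\Lambda$ is diagonal with entries at least $\lambda_*$. So observing $y_r$ is equivalent to observing $z+r\Lambda^{-1}\Gamma$. Adding independent Gaussian noise raises every noise variance to $(r/\lambda_*)^2$. By data processing, and since $a$ is a function of $z$,
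$$
I(y;y_r\,|\,a,\alpha)\geq I\left(z;z+(r/\lambda_*)\Gamma\,|\,a\right)\geq J(r/\lambda_*)-H(a).
$$
Substituting these bounds in~\eqref{eq:chain} with $r=\lambda_*^n$, we get
$$
I(\alpha;y)\leq\liminf_{n\to\infty}\left(J(\lambda_*^n)-J(\lambda_*^{n-1})\right)\leq\liminf_{n\to\infty}\frac{J(\lambda_*^n)}n.
$$
By~\eqref{eq:cap}, the right-hand side is at most $d\log(1/\lambda_*)$.
\end{proof}

\end{document}
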